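# Stability of Riemann solutions of arbitrary amplitude for the compressible Navier–Stokes equations and their Maxwell relaxation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the viscous wave pattern of every vacuum-free Riemann solution of barotropic gas dynamics is asymptotically stable, with no restriction on the strength of its shocks or rarefactions. This holds for the Navier–Stokes equations with any convex pressure and any positive viscosity law. It also holds for Maxwell's relaxed system, uniformly in small relaxation times. Perturbations need only be small in a Sobolev norm. For heat-conducting ideal gases we prove the corresponding result for spectrally stable shocks and rarefactions of any strength, separated by a weak contact wave.

## 1. Introduction

We study, for $x\in\mathbb R$ and $\tau\ge0$,
$$v_t=u_x,\qquad u_t+p(v)_x=\Pi_x,\qquad \tau\Pi_t+\nu(v)\Pi=u_x. \tag{1.1}$$
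Here $p,\nu\in C^\infty(0,\infty)$, $p'<0<p''$ and $\nu>0$. We write $c=\sqrt{-p'}$. For $\tau=0$ this is the barotropic Navier–Stokes system, and $\nu=v/\mu$ corresponds to constant viscosity $\mu$. For $\tau>0$ and $\nu=v/\mu$ it is the relaxed system of Guan and Hu [1], with relaxation parameter $\mu\tau$.

### Previous results

Matsumura and Nishihara [2] proved stability of viscous shocks and of rarefactions separately, and posed the problem of their superposition. Kang, Vasseur and Wang solved it for **weak** waves by the method of $a$-contraction with shifts [3], and then treated heat-conducting gases [4]. The method also covers two weak shocks [5], the relaxed system [1], general viscous systems (see [6]), large perturbations of a shock [7], and an inflow pattern with a large rarefaction [8]. The shocks are weak in all these results. Indeed, viscous $a$-contraction can fail for large shocks [9].

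For **large** shocks, Mascia and Zumbrun [10] showed that spectral stability implies stability under integrable perturbations. Vasseur and Yao [11] and He and Huang [12] proved stability of barotropic shocks of any strength under zero-mass perturbations. There are extensions to two separated shocks [13] and to periodic perturbations [14]. These arguments use Green functions or antiderivatives, and they allow neither a rarefaction nor a general $H^1$ perturbation.

To our knowledge, no stability theorem was known for a Navier–Stokes shock of arbitrary strength superposed with a rarefaction.

### The composite wave

Fix a vacuum-free Riemann solution of $v_t=u_x$, $u_t+p(v)_x=0$. It consists of a 1-wave from $U_-$ to $U_m$ and a 2-wave from $U_m$ to $U_+$, where $U=(v,u)$. Let $I\subset\{1,2\}$ index the shocks. An absent wave counts as a constant rarefaction. The subscripts $l,r$ denote the left and right states of a given wave.

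*Shocks.* A shock of speed $\sigma=\sigma_i$ satisfies $\sigma(v_r-v_l)>0$. The function $g(v)=\sigma^2(v_l-v)+p(v_l)-p(v)$ is positive between its simple zeros $v_l,v_r$. For small $\tau$, the travelling wave $S_i^\tau=(\hat v,\hat u,\hat\Pi)$ is given by
$$\sigma\bigl(1+\tau g'(\hat v)\bigr)\hat v'=\nu(\hat v)g(\hat v),\qquad \hat u=u_l-\sigma(\hat v-v_l),\qquad \hat\Pi=-g(\hat v), \tag{1.2}$$
with $\hat v(0)=(v_l+v_r)/2$. Given a position $y_i(t)$, put $Z^i=(v^i,u^i,\Pi^i)=S_i^\tau(x-y_i(t))$.

*Rarefactions.* Let $w$ solve $w_t+ww_x=0$ with
$$w(0,x)=w_0(x)=\tfrac12(w_l+w_r)+\tfrac12(w_r-w_l)\tanh x,\qquad w_{l,r}=(-1)^ic(v_{l,r}).$$
Let $U^i=(v^i,u^i)$ be the point of the rarefaction curve where $(-1)^ic(v^i)=w$. It solves the inviscid system, and its uniform distance to the centred rarefaction tends to zero [2]. Put $Z^i=(v^i,u^i,\Pi^i)$ with $\Pi^i=u^i_x/\nu(v^i)$.

Define
$$\bar Z=(\bar v,\bar u,\bar\Pi)=Z^1+Z^2-(U_m,0),\qquad (\phi,\psi,q)=(v,u,\Pi)-\bar Z,\qquad W=(\phi,\psi).$$
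Let $s=1$ if $\tau=0$ and $s=2$ if $\tau>0$, and set
$$\mathcal E(t)=\|W\|_{H^s}^2+\tau\|q\|_{H^s}^2 .$$

### Results

**Theorem 1.** *For every vacuum-free Riemann solution there are $\tau_*,\varepsilon_*,T_*,C>0$ with the following property. Let $0\le\tau\le\tau_*$, $t_0\ge T_*$ and $y_i(t_0)=\sigma_it_0$. Prescribe data at time $t_0$ with $\mathcal E(t_0)\le\varepsilon_*^2$. Then (1.1) has a unique global strong solution, and there are $C^1$ shock positions $y_i(t)$ such that*
$$\sup_{t\ge t_0}\mathcal E+\int_{t_0}^\infty\Bigl(\|W_x\|_{H^{s-1}}^2+\|q\|_{H^s}^2+\sum_{i\in I}|\dot y_i-\sigma_i|^2\Bigr)dt\le C\bigl(\mathcal E(t_0)+t_0^{-1/3}\bigr).$$
*As $t\to\infty$, $\|W\|_{L^\infty}\to0$ and $\dot y_i\to\sigma_i$. If $\tau>0$, then also $\|q\|_{L^\infty}\to0$.*

The system is autonomous, so $t_0\ge T_*$ says only that the waves start separated and the rarefactions start spread out. This is what makes a sum of large waves an approximate solution. For a single shock the condition is vacuous by translation invariance. In particular, every barotropic Navier–Stokes shock is asymptotically stable, up to a shift, under small $H^1$ perturbations.

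The second result concerns the ideal gas, with $p=\vartheta/v$, positive constants $c_v,\mu,k$, and $\gamma=1+1/c_v$:
$$v_t=u_x,\qquad u_t+p_x=\Bigl(\frac{\mu u_x}v\Bigr)_x,\qquad c_v\vartheta_t+pu_x=\Bigl(\frac{k\vartheta_x}v\Bigr)_x+\frac{\mu u_x^2}v. \tag{1.3}$$
Call a shock *spectrally stable* if the linearization about its profile has no eigenfunction in $H^1\times H^2\times H^2$ with eigenvalue $\lambda\ne0$, $\operatorname{Re}\lambda\ge0$.

**Theorem 2.** *Suppose the Riemann solution with end states $U^0_\pm$ is vacuum-free and consists of a 1-wave and a 3-wave of arbitrary nonzero strengths. Suppose its shocks are spectrally stable. Then there are $\varepsilon_*,T_*,C>0$ with the following property.*

*Let $|U_\pm-U_\pm^0|\le\varepsilon_*$, and let $\bar U$ be the composite of the corresponding 1-wave, viscous contact wave and 3-wave (Section 7). Put $W=(v,u,\vartheta)-\bar U$. If $t_0\ge T_*$, $y_i(t_0)=\sigma_it_0$ and $\|W(t_0)\|_{H^1}\le\varepsilon_*$, then the solution of (1.3) is global. For suitable shock positions,*
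$$\sup_{t\ge t_0}\|W\|_{H^1}^2\le C\bigl(\|W(t_0)\|_{H^1}^2+t_0^{-1/3}\bigr),\qquad \|W\|_{L^\infty}\to0,\qquad \dot y_i\to\sigma_i .$$

Weak shocks are spectrally stable [15]. Humpherys [16] recently proved that sufficiently strong shocks are too, in a parameter range that includes $1<\gamma<3$, $2/3<k/(c_v\mu)\le9/5$. For other shocks, Theorem 2 is conditional.

Theorem 1 has no spectral hypothesis. Its constants come from compactness and are not explicit, so for weak waves we do not claim to recover the explicit range of $\tau$ in [1].

### Method

We do not seek a contraction inside the shock layer. The proof has four steps.

1. Energy estimates control everything by a local norm near the shocks (Section 3).
2. A compactness argument, modelled on the limiting absorption principle, bounds this local norm by the entropy flux entering a large neighbourhood of each shock (Section 4). It uses the absence of unstable eigenvalues and a sign condition on the *inviscid* jump relations.
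3. That flux is controlled by a relative entropy whose weight *vanishes on the shock layers* (Section 5).
4. A Gaussian time weight, as in Carleman estimates, turns the frequency-by-frequency bound of step 2 into an a priori estimate on finite time intervals (Section 6).

Linear theory is used only near the shocks, so the rarefactions do not enter it.

Relative entropy is due to Dafermos and DiPerna. The sign condition in step 2 is a linearized form of the inviscid $a$-contraction of Kang and Vasseur [17]. The eigenvalue argument is the effective-velocity estimate of [11, 12].

## 2. The perturbation equations

We write $\|\cdot\|$ for the $L^2$ norm and $\partial$ for the space derivative. Define the shock positions by the ordinary differential equations
$$\beta_i:=\dot y_i-\sigma_i=-\int v^i_x\,\phi\,dx,\qquad i\in I. \tag{2.1}$$
Their right sides are locally Lipschitz in the positions.

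Local existence and uniqueness are standard: see [3, 4] for the viscous systems and [18] for the symmetrizable hyperbolic case $\tau>0$. The solution continues while $\mathcal E$ stays small. The energy identities below are justified by the usual mollification.

It therefore suffices to prove an a priori estimate under the assumption
$$\mathcal E\le\varepsilon^2\ \text{ on }[t_0,T],\qquad \tau\le\varepsilon,\qquad t_0\ge\varepsilon^{-2}, \tag{H}$$
with $\varepsilon$ small. Constants $C,c_0>0$ depend on the Riemann solution, but not on $\varepsilon,\tau,t_0,T$.

**Bounds on the waves.** By (1.2), $\hat v^\tau(\xi)=\hat v^0(\xi+O(\tau|\xi|))$. Since the zeros of $g$ are simple, there is $\kappa>0$ such that, for all $j\ge0$,
$$|\partial^{j+1}S_i^\tau|\le C_je^{-2\kappa|\xi|},\qquad |\partial^j(S_i^\tau-S_i^0)|\le C_j\tau e^{-2\kappa|\xi|}. \tag{2.2}$$

For a rarefaction write $x=z+tw_0(z)$. Then $w_x=w_0'/(1+tw_0')$, and induction gives $|\partial^jw|\le C_jw_0'/(1+tw_0')^3$ for $j\ge2$. Hence
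$$u^i_x\ge0,\qquad \|U^i_x\|_{L^\infty}\le C/t,\qquad \|U^i_x\|_{L^1}\le C,\qquad \|\partial^jU^i\|_{L^1\cap L^\infty}\le C_j/t\quad(j\ge2).$$

By (H), $|y_i-\sigma_it|\le C\varepsilon t$. Thus $Z^1-(U_m,0)$ and its space derivatives are $O(e^{-c_0(t+|x|)})$ for $x\ge0$. The same holds for $Z^2$ on $x\le0$. Together with (2.2), this gives
$$\bigl|\partial_\xi^j\bigl(\bar Z(t,y_i+\xi)-S_i^0(\xi)\bigr)\bigr|\le C_j\varepsilon e^{\kappa|\xi|/2},\qquad i\in I. \tag{2.3}$$

**Equations.** Put $\bar\nu=\nu(\bar v)$, $\bar c=c(\bar v)$ and $N=p(v)-p(\bar v)+\bar c^2\phi\ge0$. Then
$$\begin{aligned}
\phi_t-\psi_x&=h_1,\\
\psi_t-(\bar c^2\phi+q-N)_x&=h_2,\\
\tau q_t+\nu(v)q+(\nu(v)-\bar\nu)\bar\Pi-\psi_x&=h_3.
\end{aligned} \tag{2.4}$$
Here $h=\sum_{i\in I}\beta_i(v^i_x,u^i_x,\tau\Pi^i_x)+e$, where $e_1=0$ and
$$e_2=\sum_{i\notin I}\Pi^i_x-\bigl(p(\bar v)-p(v^1)-p(v^2)\bigr)_x,\qquad e_3=-\tau\sum_{i\notin I}\Pi^i_t-\sum_i(\bar\nu-\nu(v^i))\Pi^i.$$
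The bounds on the waves give $\|\partial^je\|_{L^1\cap L^\infty}\le C_j/t$.

**Notation.** Set
$$\chi=\sum_{i\in I}e^{-2\kappa|x-y_i|},\qquad \mathcal L=\sum_{i\in I}\int e^{-\kappa|x-y_i|}|W|^2dx,$$
$$\mathcal D_0=\mathcal L+\|q\|^2,\qquad \mathcal D_j=\mathcal D_{j-1}+\|\partial^j(\phi,\psi,q)\|^2,\qquad \mathcal D=\mathcal D_s,$$
$$\mathcal N=\varepsilon\mathcal D^{1/2}+t^{-1},\qquad \mathcal R=\varepsilon\mathcal D+t^{-4/3}.$$
Since $t^{-1}\mathcal D^{1/2}\le t^{-2/3}\mathcal D+t^{-4/3}$, we have $\mathcal N\mathcal D^{1/2}+\mathcal N^2\le C\mathcal R$.

The functions $\bar\Pi$, $\bar Z_x$, $\bar Z_t$ and their space derivatives are $O(\chi+1/t)$. Moreover
$$|\beta|\le C\mathcal L^{1/2},\qquad \|(\chi+1/t)W\|+\|h\|_{H^2}\le C(\mathcal L^{1/2}+1/t). \tag{2.5}$$
Because $H^s$ is an algebra, $\|N_x\|_{H^{s-1}}+\|h_3\|_{H^s}\le C\mathcal N$, and the last equation of (2.4) can be written
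$$\tau q_t+\bar\nu q+\nu'(\bar v)\bar\Pi\phi-\psi_x=n_1,\qquad \|n_1\|_{H^s}\le C\mathcal N. \tag{2.6}$$

We also use $\rho=b(\phi-\tau q)$, where $b=1/\bar\nu$. It satisfies
$$\rho_t=q+bh_1+n_2,\qquad \|n_2\|_{H^s}\le C\mathcal N. \tag{2.7}$$
Indeed, $b_t=-b^2\nu'(\bar v)\bar v_t$ and $\bar\nu\bar\Pi-\bar v_t=h_1-h_3-\tau\bar\Pi_t$, so
$$\begin{aligned}n_2={}&b(\nu(v)-\bar\nu)q-bh_3-\tau b_tq+b\bigl(\nu(v)-\bar\nu-\nu'(\bar v)\phi\bigr)\bar\Pi\\&+b^2\nu'(\bar v)(h_1-h_3-\tau\bar\Pi_t)\phi .\end{aligned}$$
Each term is $O(\mathcal N)$ in $H^s$ by (H) and (2.5).

## 3. An energy estimate with a local remainder

The relative entropy is
$$\eta=\tfrac12\psi^2+\int_{\bar v}^v\bigl(p(\bar v)-p(z)\bigr)dz+\tfrac\tau2q^2\simeq|W|^2+\tau q^2 .$$
With $J=\psi(p(v)-p(\bar v)-q)$, equations (2.4) give
$$\eta_t+J_x+\nu(v)q^2+\sum_{i\notin I}u^i_xN=\Sigma, \tag{3.1}$$
where
$$\Sigma=\sum_{i\in I}\dot y_iv^i_xN-(p(v)-p(\bar v))h_1+\psi h_2+qh_3-(\nu(v)-\bar\nu)\bar\Pi q.$$
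The rarefaction term in (3.1) is nonnegative, whatever the wave strength.

Pointwise,
$$|\Sigma|\le C\chi(|W|+|\beta|)(|W|+|q|)+C(|e|+|\phi|/t)|q|+|e||\psi|.$$
Also $\int|e||\psi|\le Ct^{-1}\|\psi\|^{1/2}\|\psi_x\|^{1/2}\le C\mathcal R$. So for every $R\ge0$, with $C$ independent of $R$,
$$\int_{\{|x-y_i|\ge R\ \forall i\in I\}}|\Sigma|\,dx\le Ce^{-\kappa R}\mathcal L^{1/2}\bigl(\mathcal L^{1/2}+\|q\|\bigr)+C\mathcal R. \tag{3.2}$$

**Proposition 3.** *For small $\varepsilon$ there is a functional $E\simeq\mathcal E$ such that*
$$\dot E+c_0\mathcal D\le C\mathcal L+Ct^{-4/3}. \tag{3.3}$$

*Proof.* Taking $R=0$ in (3.2) gives
$$\frac d{dt}\int\eta+c_0\mathcal D_0\le C\mathcal L+C\mathcal R. \tag{3.4}$$

Fix $1\le j\le s$. Write $F\approx G$ if $\|F-G\|\le C(\mathcal D_{j-1}^{1/2}+\mathcal N)$. Leibniz' rule and (2.4)–(2.7) give
$$\partial^{j-1}\psi_t\approx\bar c^2\partial^j\phi+\partial^jq,\qquad \tau\partial^{j-1}q_t\approx\partial^j\psi,$$
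$$\partial^j\rho\approx b\,\partial^j\phi,\qquad \partial^j\rho_t\approx\partial^jq,\qquad \partial^{j-1}\rho_t\approx0 .$$
Define
$$B_j=\int\Bigl(\tfrac12(\partial^j\rho)^2-\partial^j\rho\,\partial^{j-1}\psi-\tau\,\partial^{j-1}q\,\partial^j\psi\Bigr).$$
Integrating by parts and using $\tau\le\varepsilon$,
$$\begin{aligned}\dot B_j&=\int\partial^j\rho\,(\partial^j\rho_t-\partial^{j-1}\psi_t)+\int(\partial^{j-1}\rho_t-\tau\partial^{j-1}q_t)\,\partial^j\psi+\tau\int\partial^jq\,\partial^{j-1}\psi_t\\
&\le-c_0\|\partial^jW\|^2+C(\mathcal D_{j-1}\mathcal D_j)^{1/2}+C\mathcal R.\end{aligned} \tag{3.5}$$

Next let
$$A_j=\tfrac12\int\bigl(c(v)^2(\partial^j\phi)^2+(\partial^j\psi)^2+\tau(\partial^jq)^2\bigr).$$
We have $\partial^j(p(v)-p(\bar v))=-c(v)^2\partial^j\phi+m_j$, where
$$m_1=(p'(v)-p'(\bar v))\bar v_x,\qquad m_2=\partial m_1+p''(v)v_x\phi_x.$$
Since $\phi_x$ is bounded when $s=2$, in both cases
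$$\|\partial m_j\|\le C\bigl(\|\partial^j\phi\|+\mathcal D_{j-1}^{1/2}+\mathcal N\bigr).$$
Differentiate $A_j$ using the first two equations of (2.4) and (2.6). The terms with $j+1$ derivatives cancel after integration by parts, and $|(c(v)^2)_t|\le C(1+|\psi_x|)$. This leaves
$$\dot A_j+c_0\|\partial^jq\|^2\le C\|\partial^jW\|^2+C\mathcal D_{j-1}+C\mathcal R+C\|\psi_x\|_{L^\infty}\|\partial^j\phi\|^2. \tag{3.6}$$
We have $\|\psi_x\|_{H^1}\le C(\mathcal D^{1/2}+\mathcal N)$. This holds by definition if $s=2$, and by (2.6) if $\tau=0$. As $\|\partial^j\phi\|^2\le\varepsilon\mathcal D^{1/2}$, the last term of (3.6) is $O(\mathcal R)$.

For a small fixed $\delta_0$, put $E_j=B_j+\delta_0A_j$. By (3.5), (3.6) and Young's inequality,
$$\dot E_j+c_0\mathcal D_j\le C\mathcal D_{j-1}+C\mathcal R.$$
With $\mathcal E_j=\|\partial^jW\|^2+\tau\|\partial^jq\|^2$, we also have $c_0\mathcal E_j-C\mathcal E_{j-1}\le E_j\le C\mathcal E$.

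Take $E=\int\eta+\sum_{j=1}^s\delta_jE_j$ with fixed $1\gg\delta_1\gg\delta_2$. Add these inequalities to (3.4) and absorb $C\varepsilon\mathcal D$. ∎

Since $\mathcal L\le2\mathcal E$, Gronwall's inequality gives the crude bound
$$\mathcal E(t)\le Ce^{C(t-t')}\bigl(\mathcal E(t')+t_0^{-1/3}\bigr),\qquad t_0\le t'\le t\le T. \tag{3.7}$$

## 4. The linearized shock

Fix one shock, of speed $\sigma$. In this section $S=(\hat v,\hat u,\hat\Pi)$ is its profile for $\tau=0$, $\hat c=c(\hat v)$, and $\hat b=1/\nu(\hat v)$.

For complex functions $Y=(W,q)=(\phi,\psi,q)$ of $\xi$, define
$$\Lambda(Y)=\int e^{-\kappa|\xi|}|W|^2,\qquad \|Y\|_{\mathcal H}^2=\Lambda(Y)+\|W'\|^2+\|q\|_{H^1}^2,\qquad \|f\|_*^2=\int e^{-2\kappa|\xi|}|f|^2 .$$
Let $\mathcal H$ and $L^2_*$ be the corresponding Hilbert spaces. We have $|W(\xi)|\le C(1+|\xi|)^{1/2}\|Y\|_{\mathcal H}$, and weakly convergent sequences in $\mathcal H$ converge locally uniformly.

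Put $M_\tau=\operatorname{diag}(1,1,\tau)$ and $\ell(Y)=-\int\hat v'\phi$. Define bounded operators $\mathcal H\to L^2_*$ by
$$L_0Y=\begin{pmatrix}(\sigma\phi+\psi)'\\ (\sigma\psi+\hat c^2\phi+q)'\\ \psi'-\nu(\hat v)q-\nu'(\hat v)\hat\Pi\phi\end{pmatrix},\qquad LY=L_0Y+\ell(Y)M_0S'.$$
Differentiating the profile equations gives $L_0S'=0$. Since $\hat\Pi=-\sigma\hat b\hat v'$, the third component of $LY$ vanishes exactly when
$$q=\hat b\psi'-\sigma\hat b'\phi. \tag{4.1}$$

**Lemma 4.** *If $Y\in\mathcal H$ and $LY=\lambda M_0Y$, with $\operatorname{Re}\lambda\ge0$ and $\lambda\ne0$, then $Y=0$.*

*Proof.* The function $\tilde Y=Y-\lambda^{-1}\ell(Y)S'$ satisfies $L_0\tilde Y=\lambda M_0\tilde Y$. Denote its components by $(\phi,\psi,q)$. The first two equations show that $\phi,\psi\in L^2$. Therefore
$$V=\frac{\sigma\phi+\psi}\lambda,\qquad H=\frac{\sigma\psi+\hat c^2\phi+q}\lambda-\hat b\phi$$
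belong to $H^1$, and $V'=\phi$.

Let $D=\lambda-\sigma\partial_\xi$. Then $\psi'=D\phi$, so (4.1) reads $q=D(\hat b\phi)$. Hence
$$DV=\psi=H'+(\hat bV')',\qquad DH=\hat c^2V'.$$
Multiply by $\overline V$ and $\overline H/\hat c^2$, add, and take real parts:
$$\operatorname{Re}\lambda\int\Bigl(|V|^2+\frac{|H|^2}{\hat c^2}\Bigr)+\int\hat b|V'|^2+\int\frac{\sigma\hat v'\,p''(\hat v)}{2\hat c^4}|H|^2=0 .$$
Since $\sigma\hat v'>0$, we get $V=H=0$, and so $\tilde Y=0$.

Applying $\ell$ to $\tilde Y$ now gives $(\lambda+\|\hat v'\|^2)\ell(Y)=0$. Thus $\ell(Y)=0$ and $Y=0$. ∎

For $A\ge1$, let $\alpha$ be the continuous function that equals $1$ on $(-\infty,-2]$, $0$ on $[-1,1]$ and $A$ on $[2,\infty)$, and is affine on the two remaining intervals. For $R\ge1$ put $a_R(\xi)=\alpha(\operatorname{sgn}(\sigma)\xi/R)$. This weight is $1$ behind the shock, $0$ on the layer and $A$ ahead of it. Define the flux form
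$$F_R(Y)=\int a_R'\Bigl[\frac\sigma2\bigl(|\psi|^2+\hat c^2|\phi|^2\bigr)+\operatorname{Re}\bigl(\overline\psi\,(\hat c^2\phi+q)\bigr)\Bigr]d\xi .$$

**Lemma 5.** *For every sufficiently large $A$ there are $C_1,R_0$ such that $\Lambda\le C_1F_R$ on $\ker L$ for all $R\ge R_0$.*

*Proof.* By the reflection $(x,u)\mapsto(-x,-u)$ we may assume $\sigma>0$. Then $d=v_r-v_l>0$ and $c_r<\sigma<c_l$.

Let $LY=0$ and $\beta=\ell(Y)$. Integration gives constants $k_1,k_2$ with
$$\sigma\phi+\psi=k_1+\beta(v_r-\hat v),\qquad \sigma\psi+\hat c^2\phi+q=k_2-\sigma\beta(v_r-\hat v). \tag{4.2}$$
Since $q\to0$ at infinity and $c_{l,r}\ne\sigma$, the function $W$ has limits $W_l$ at $-\infty$ and $W_r$ at $+\infty$. If $W_r=0$, then $k_1=k_2=0$.

The map $Y\mapsto(W_r,\beta)$ is injective on $\ker L$. Indeed, if both vanish, (4.1) and (4.2) give
$$\psi=-\sigma\phi,\qquad \sigma(\hat b\phi)'=(\hat c^2-\sigma^2)\phi.$$
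The solutions of this scalar equation are the multiples of $\hat v'$, so $\ell(Y)=0$ forces $Y=0$. In particular, $\ker L$ is finite-dimensional.

On $\ker L$, as $R\to\infty$, the form $F_R$ converges to $AQ_r(W_r)-Q_l(W_l)$, where
$$Q_{l,r}(W)=\frac\sigma2\bigl(|\psi|^2+c_{l,r}^2|\phi|^2\bigr)+c_{l,r}^2\operatorname{Re}(\phi\overline\psi).$$
The form $Q_r$ is positive definite because $\sigma>c_r$. If $W_r=0$, then (4.2) gives
$$W_l=\frac{\beta d}{c_l^2-\sigma^2}\bigl(-2\sigma,\ c_l^2+\sigma^2\bigr),\qquad -Q_l(W_l)=\frac{\sigma d^2(3c_l^2+\sigma^2)}{2(c_l^2-\sigma^2)}|\beta|^2 .$$
Thus $-Q_l(W_l)$ is positive definite on the null space of the nonnegative form $Q_r(W_r)$. In finite dimensions it follows that $AQ_r(W_r)-Q_l(W_l)$ is positive definite for large $A$. The convergence of $F_R$ is uniform on the unit sphere of $\ker L$, which proves the lemma. ∎

Fix $A,C_1,R_0$ valid for all the shocks. It is essential that $C_1$ does not depend on $R$.

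**Proposition 6.** *For $R\ge R_0$ and $\delta>0$ there is $B=B(R,\delta)\ge1$ such that*
$$K(Y):=\Lambda(Y)-C_1F_R(Y)\le\delta\|Y\|_{\mathcal H}^2+B\|(\lambda M_\tau-L)Y\|_*^2 \tag{4.3}$$
*whenever $Y\in\mathcal H$, $\operatorname{Re}\lambda\ge0$ and $0\le\tau\le1/B$.*

*Proof.* The Hermitian form $K$ is bounded and sequentially weakly continuous on $\mathcal H$. If the claim fails, there are $\tau_n\to0$, $\operatorname{Re}\lambda_n\ge0$ and $\|Y_n\|_{\mathcal H}=1$ with
$$K(Y_n)\ge\delta,\qquad \|(\lambda_nM_{\tau_n}-L)Y_n\|_*\to0.$$
Along a subsequence $Y_n\rightharpoonup Y$ with $K(Y)\ge\delta$, and one of three cases occurs.

* If $|\lambda_n|\to\infty$, then $W=0$, because $\lambda_nW_n$ is bounded in $L^2_*$. Hence $K(Y)=0$.
* If $\lambda_n\to\lambda\ne0$, then $LY=\lambda M_0Y$, and $Y=0$ by Lemma 4.
* If $\lambda_n\to0$, then $LY=0$, and $K(Y)\le0$ by Lemma 5.

Each case contradicts $K(Y)\ge\delta$. ∎

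## 5. The nonlinear solution near and away from the shocks

For $i\in I$ let $Y_i(t,\xi)=(\phi,\psi,q)(t,y_i(t)+\xi)$. A superscript $i$ marks the objects of Section 4 belonging to the $i$-th shock. Then $\|Y_i\|_{\mathcal H}^2\le\mathcal D$ and $\mathcal L=\sum_i\Lambda(Y_i)$. Put $\mathcal F=\sum_iF^i_R(Y_i)$.

Near each shock the linear equation holds up to a small error:
$$M_\tau\partial_tY_i-L^iY_i=f_i,\qquad \|f_i\|_*\le C\mathcal N. \tag{5.1}$$
To check this, compare with (2.4) and (2.6). The error $f_i$ consists of the following terms.

* The terms $\beta_iW_x$, $\tau\dot y_iq_x$, $N_x$, $e_2$ and $n_1$. These are $O(\mathcal N)$ in $L^2$.
* Differences between coefficients evaluated at $\bar Z$ and at $S_i^0$. By (2.3), these contribute $O(\varepsilon\mathcal D^{1/2})$ in $L^2_*$.
* The shift term of the other shock, and the error from replacing $S_i^\tau$ by $S_i^0$ in the $i$-th shift term. By (2.2) and (2.3), these are $O(\varepsilon\mathcal L^{1/2})$ in $L^2_*$.

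Away from the shocks we use the nonlinear entropy identity.

**Proposition 7.** *Let $a(t,x)=\prod_{i\in I}a^i_R(x-y_i(t))$. If $\varepsilon$ is small depending on $R$, then*
$$\frac d{dt}\int a\eta+\mathcal F\le(Ce^{-\kappa R}+C_R\varepsilon)\mathcal D+Ct^{-4/3}, \tag{5.2}$$
*where $C$ is independent of $R$.*

*Proof.* If there are two shocks, (H) gives $y_2-y_1\ge4R$ for small $\varepsilon$. So wherever one factor of $a$ varies, the other equals $1$. Multiply (3.1) by $a$, discard the nonnegative terms, and use (3.2):
$$\frac d{dt}\int a\eta+\sum_{i\in I}\int(a^i_R)'(x-y_i)\,(\dot y_i\eta-J)\,dx\le Ce^{-\kappa R}\mathcal D+C\mathcal R.$$
On $|x-y_i|\le2R$, Taylor's formula, (H) and (2.3) give
$$\dot y_i\eta-J=\frac{\sigma_i}2(\psi^2+\hat c^2\phi^2)+\psi(\hat c^2\phi+q)+O_R(\varepsilon)(|W|^2+q^2).$$
The integral of the error over this interval is at most $C_R\varepsilon\mathcal D$. ∎

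## 6. Proof of Theorem 1

Let
$$\mathcal K=\mathcal L-C_1\mathcal F,\qquad \mathcal M=\min(\mathcal D,\mathcal E),\qquad \mathcal I=\mathcal E(t_0)+t_0^{-1/3}.$$
Directly from the definitions,
$$\|M_\tau Y_i\|_*^2\le\mathcal M,\qquad |\mathcal K|\le\delta\mathcal D+C_\delta\mathcal E. \tag{6.1}$$
We take $\varepsilon\le1/B(R,\delta)$. Until $R$ and $\delta$ are fixed, constants without subscripts do not depend on them.

**Step 1: from frequency to time.** Let $z(t)$ be a real Lipschitz function supported in $[t_0,T]$, and let $\gamma\ge0$ be a constant. By (5.1),
$$\bigl((\partial_t+\gamma)M_\tau-L^i\bigr)(zY_i)=zf_i+(z'+\gamma z)M_\tau Y_i .$$
Take the Fourier transform in $t$ and apply (4.3) on the line $\operatorname{Re}\lambda=\gamma$. Plancherel's theorem and summation over $i$ give
$$\int z^2\mathcal K\,dt\le2\delta\int z^2\mathcal D\,dt+CB\int\bigl(z^2\mathcal N^2+(z'+\gamma z)^2\mathcal M\bigr)dt. \tag{6.2}$$

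**Step 2: a Gaussian weight.** Let $0<\theta<1$ and $T_1\ge2$, to be chosen. Suppose $t_1\ge t_0$ and $t_2:=t_1+T_1\le T$. Put
$$\omega(t)=\exp\bigl(-\tfrac12\theta^2(t-t_1)_+^2\bigr),\qquad \gamma(t)=-\omega'/\omega=\theta^2(t-t_1)_+,\qquad X=\int_{t_0}^{t_2}\omega^2\mathcal D\,dt.$$
Let $\varsigma(t)=\min(1,t-t_0,t_2-t)_+$ and $P=[t_0,t_0+1]\cup[t_2-1,t_2]$. Fix $\Xi\in C_c^\infty(-1,1)$ with $\int\Xi^2=1$.

For each $t'\in\mathbb R$, apply (6.2) with the constant $\gamma(t')$ and the function
$$z_{t'}(t)=\theta^{1/2}\,\Xi(\theta(t-t'))\,\varsigma(t)\,\omega(t).$$
On its support, $|\gamma(t)-\gamma(t')|\le\theta$. Therefore
$$\int z_{t'}^2\,dt'=\varsigma^2\omega^2,\qquad \int\bigl(\partial_tz_{t'}+\gamma(t')z_{t'}\bigr)^2dt'\le C\omega^2(\theta^2+\mathbf 1_P).$$
Integrate (6.2) in $t'$. Bound $(1-\varsigma^2)\mathcal K$ by (6.1). Use $\mathcal M\le\mathcal D$ for the $\theta^2$ term and $\mathcal M\le\mathcal E$ for the $\mathbf 1_P$ term. This gives
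$$\int_{t_0}^{t_2}\omega^2\mathcal K\le\bigl(3\delta+CB(\varepsilon^2+\theta^2)\bigr)X+C_{R,\delta}\Bigl(\mathcal I+\int_P\omega^2\mathcal E\Bigr). \tag{6.3}$$

**Step 3: absorption.** Since $\omega$ is nonincreasing and $\omega(t_0)=1$, every nonnegative absolutely continuous function $f$ satisfies $\int_{t_0}^{t_2}\omega^2\dot f\ge-f(t_0)$. Hence (3.3) and (5.2) give
$$X\le C\mathcal I+C\int_{t_0}^{t_2}\omega^2\mathcal L,\qquad \int_{t_0}^{t_2}\omega^2\mathcal F\le C\mathcal I+(Ce^{-\kappa R}+C_R\varepsilon)X.$$
Insert $\mathcal L=\mathcal K+C_1\mathcal F$ and use (6.3):
$$X\le\bigl[C(e^{-\kappa R}+\delta)+C_{R,\delta}(\varepsilon+\theta^2)\bigr]X+C_{R,\delta}\Bigl(\mathcal I+\int_P\omega^2\mathcal E\Bigr).$$
First fix $R$ large and $\delta$ small. Then fix $\theta$ and $\varepsilon$ so small that the bracket is at most $1/2$.

Integrating (3.3) over $[t_0,t_1]$ also gives $\mathcal E(t_1)\le C\mathcal I+CX$. Estimating the integral over $P$ by (3.7), we obtain
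$$\mathcal E(t_1)+X\le C\mathcal I+Ce^{-\theta^2(T_1-1)^2+CT_1}\bigl(\mathcal E(t_1)+\mathcal I\bigr).$$
The constants do not depend on $T_1$. Fix $T_1$ so large that the last coefficient is at most $1/2$. Then
$$\mathcal E(t_1)+\int_{t_0}^{t_1}\mathcal D\le C\mathcal I\qquad\text{for }t_0\le t_1\le T-T_1.$$
The rest of $[t_0,T]$ has length at most $T_1$, and is covered by (3.7) and (3.3). Thus
$$\sup_{[t_0,T]}\mathcal E+\int_{t_0}^T\mathcal D\,dt\le C_*\mathcal I, \tag{6.4}$$
with $C_*\ge1$ independent of $T$, $t_0$ and $\tau$.

**Step 4: conclusion.** Take $\tau_*=\varepsilon$. Choose $\varepsilon_*$ and $T_*\ge\varepsilon^{-2}$ with $C_*(\varepsilon_*^2+T_*^{-1/3})\le\varepsilon^2/2$. Then (6.4) strictly improves (H). By continuation the solution is global, and (6.4) holds with $T=\infty$. Together with (2.5), this is the stated estimate.

By (2.4), $\|W_t\|\le C(\mathcal D^{1/2}+1/t)$, which is square integrable in time. So $W$ is uniformly continuous in time with values in $L^2$. By the $H^1$ bound, the same holds with values in $L^\infty$. Also
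$$\int_{t_0}^\infty\|W\|_{L^\infty}^4dt\le C\int_{t_0}^\infty\|W\|^2\|W_x\|^2dt<\infty.$$
Hence $\|W\|_{L^\infty}\to0$, and $\beta_i\to0$ by (2.1). If $\tau>0$, then $q,q_t\in L^2_tH^1_x$ by (2.6), so $\|q\|_{H^1}\to0$. ∎

## 7. Proof of Theorem 2

Section 6 used only (3.3), (4.3), (5.1), (5.2), (6.1) and the bound on $W_t$. We verify these for (1.3), with $M_\tau$ replaced by the identity. Now $W=(\phi,\psi,\zeta)$ and $\mathcal E=\|W\|_{H^1}^2$. In (H), the condition $\tau\le\varepsilon$ is replaced by $|U_\pm-U_\pm^0|\le\varepsilon$.

### 7.1 The waves

The Riemann solution for $U_\pm$ has acoustic waves $O(\varepsilon)$-close to the reference ones, and a contact of strength $O(\varepsilon)$.

By Gilbarg [19], each shock has a profile, unique up to translation. It is an orbit of a planar system, joining a saddle (the state behind) to a node (the state ahead). Such an orbit depends smoothly on parameters. So (2.2) and (2.3) hold with $\varepsilon$ in place of $\tau$, where $S_i^0$ is the reference profile.

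Rarefactions are constructed from Burgers' equation as before. They satisfy $v^i_t=u^i_x\ge0$ and $c_v\vartheta^i_t=-p^iu^i_x$.

Let $p_m,u_m$ be the middle pressure and velocity, and put $k_m=kp_m/(c_v+1)$. The viscous contact wave [20] is
$$U^c=\Bigl(\frac\Theta{p_m},\ u_m+\frac{k_m\Theta_x}{p_m\Theta},\ \Theta\Bigr),\qquad \Theta_t=k_m\Bigl(\frac{\Theta_x}\Theta\Bigr)_x .$$
Here $\Theta$ is the function of $x/\sqrt t$ joining the two middle temperatures. For small $\kappa$ it satisfies $|\partial^j\Theta|\le C_j\varepsilon t^{-j/2}e^{-2\kappa x^2/t}$ for $j\ge1$.

Let $\bar U$ be the sum of the three waves minus the two middle states, with shock positions given by (2.1). Put
$$G=t^{-1/2}e^{-\kappa x^2/t},\qquad \mathcal D=\mathcal L+\|W_x\|^2+\|(\psi,\zeta)_{xx}\|^2+\|GW\|^2,$$
and define $\mathcal N,\mathcal R$ as before. With $\bar p=\bar\vartheta/\bar v$, $q_1=\mu(u_x/v-\bar u_x/\bar v)$ and $q_2=k(\vartheta_x/v-\bar\vartheta_x/\bar v)$, the equations are
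$$\begin{aligned}&\phi_t-\psi_x=h_1,\qquad \psi_t+(p-\bar p-q_1)_x=h_2,\\ &c_v\zeta_t+p\psi_x+(p-\bar p)\bar u_x-\partial q_2=\mu(u_x^2/v-\bar u_x^2/\bar v)+h_3.\end{aligned} \tag{7.1}$$
As before, $h$ is the sum of the shift terms and a residual $e$ with $e_1=0$ and $\|e\|_{L^1\cap L^\infty}\le C/t$. Also $|\bar U_x|+|\bar U_{xx}|\le C(\chi+1/t+\varepsilon G)$. Hence
$$\int\bigl(|\bar U_x|^2+|\bar U_{xx}|^2\bigr)|W|^2+\int|W||h|+\|h\|^2+\|\partial h_1\|^2\le C(\mathcal L+\mathcal R). \tag{7.2}$$

### 7.2 Entropy

Let $\Phi(z)=z-1-\ln z$, and set
$$\eta=\tfrac12\psi^2+\bar\vartheta\,\Phi(v/\bar v)+c_v\bar\vartheta\,\Phi(\vartheta/\bar\vartheta),\qquad J=\psi(p-\bar p-q_1)-q_2\zeta/\vartheta.$$
Equations (7.1) give $\eta_t+J_x+\mathcal V+\mathcal Q=O(|W||h|)$, where
$$\mathcal V=q_1\psi_x+q_2\Bigl(\frac\zeta\vartheta\Bigr)_x-\frac{\mu\zeta}\vartheta\Bigl(\frac{u_x^2}v-\frac{\bar u_x^2}{\bar v}\Bigr)\ge c_0|(\psi,\zeta)_x|^2-C|\bar U_x|^2|W|^2,$$
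$$\mathcal Q=\frac{\bar p\phi^2}{v\bar v}\bar v_t+\bigl(c_v\Phi(\bar\vartheta/\vartheta)-\Phi(v/\bar v)\bigr)\bar\vartheta_t+\frac\zeta\vartheta(p-\bar p)\bar u_x.$$
Up to an interaction error $O(e^{-c_0t})|W|^2$, a rarefaction contributes to $\mathcal Q$ the amount
$$\tfrac12\bar p\,u^i_x\Bigl[\bigl(\phi/\bar v-\zeta/\bar\vartheta\bigr)^2+\gamma(\phi/\bar v)^2+O(|W|^3)\Bigr]\ge0 .$$
The shocks contribute $O(\chi)|W|^2$, and the contact contributes $O(\varepsilon G^2)|W|^2$. Thus
$$\eta_t+J_x+c_0|(\psi,\zeta)_x|^2\le C(\chi+\varepsilon G^2+t^{-2})|W|^2+C|W||h|. \tag{7.3}$$

Define $F_R$ by integrating $a_R'$ against the quadratic part of $\sigma\eta-J$ at the reference profile. The proof of Proposition 7, applied to (7.3), gives (5.2). The bounds (6.1) are immediate.

### 7.3 The energy estimate

Integrating (7.3) gives
$$\frac d{dt}\int\eta+c_0\|(\psi,\zeta)_x\|^2\le C(\mathcal L+\mathcal R).$$

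For $\rho=\mu\ln(v/\bar v)$ we have $\rho_t=q_1+\mu h_1/\bar v$, and
$$\rho_x=\mu\phi_x/v+O(|\bar U_x||W|),\qquad (p-\bar p)_x=-p\phi_x/v+O(|\zeta_x|+|\bar U_x||W|).$$
The computation (3.5), together with (7.2), therefore gives
$$\frac d{dt}\int\bigl(\tfrac12\rho_x^2-\rho_x\psi\bigr)+c_0\|\phi_x\|^2\le C\bigl(\|(\psi,\zeta)_x\|^2+\mathcal L+\mathcal R\bigr).$$

Multiply the last two equations of (7.1) by $-\psi_{xx}$ and $-\zeta_{xx}$. The terms quadratic in $W_x$ have $L^2$ norm at most $C\|W_x\|\|(\psi,\zeta)_x\|_{L^\infty}\le C\varepsilon\mathcal D^{1/2}$. So
$$\frac d{dt}\int(\psi_x^2+c_v\zeta_x^2)+c_0\|(\psi,\zeta)_{xx}\|^2\le C\mathcal B,\qquad \mathcal B:=\|W_x\|^2+\mathcal L+\mathcal R.$$

To control $\|GW\|$ we use the heat-kernel weights of Huang, Li and Matsumura [20]. Put
$$\mathsf s=\ln(v/\bar v)+c_v\ln(\vartheta/\bar\vartheta),\qquad \pi=\ln(p/\bar p),\qquad m=|W_x|+|\bar U_x||W|.$$
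Then $|W|\simeq|(\mathsf s,\pi,\psi)|$, $|(\mathsf s,\pi)_x|\le Cm$ and $\|m\|^2\le C\mathcal B$. The physical entropy satisfies
$$(\ln v+c_v\ln\vartheta)_t=\Bigl(\frac{k\vartheta_x}{v\vartheta}\Bigr)_x+\frac{k\vartheta_x^2}{v\vartheta^2}+\frac{\mu u_x^2}{v\vartheta},$$
and $\pi=\mathsf s/c_v-\gamma\ln(v/\bar v)$. With $n=|W_x|+|\bar U_x|$, it follows that
$$\begin{aligned}\mathsf s_t&=\partial O(m)+O(nm+|h|),\\ \pi_t+\gamma\psi_x/\bar v&=\mathsf s_t/c_v+O(n|W|+|h|),\\ \psi_t+\bar p\pi_x&=\partial O(m)+O(n|W|+|h|).\end{aligned}$$

Let $\Omega_j=\int_{-\infty}^xG^j$ for $j=1,2$. Then $\Omega_1\le C$, $\partial_t\Omega_1=G_x/(4\kappa)$, $\Omega_2\le Ct^{-1/2}$ and $|\partial_t\Omega_2|\le Ct^{-3/2}$. Integrating by parts and using $n|W|\le Cm$ and (7.2), we get
$$\frac d{dt}\int\Omega_1^2\mathsf s^2+c_0\|G\mathsf s\|^2\le C\mathcal B,$$
$$-\frac d{dt}\int\Omega_2\pi\psi+c_0\|G(\pi,\psi)\|^2\le C\mathcal B+Ct^{-1/2}\int n|W|^2 .$$
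The last term is also $O(\mathcal B)$. Indeed, $t^{-1/2}|\bar U_x|\le C(\chi+t^{-3/2}+\varepsilon G^2)$, and
$$t^{-1/2}\int|W_x||W|^2\le Ct^{-1/2}\|W_x\|^{3/2}\le\|W_x\|^2+Ct^{-2}.$$

Adding these differential inequalities with successively smaller coefficients gives (3.3), with $E\simeq\mathcal E$.

### 7.4 The linear estimate

Use the norm $\|W\|_{\mathcal H}^2=\Lambda(W)+\|W'\|^2+\|(\psi,\zeta)''\|^2$. Let $L_0$ be the linearization about the reference profile $S$ in its own frame, and let $LW=L_0W+\ell(W)S'$.

The nonlinear terms of (7.1) are $O(\mathcal N)$ in $L^2$. Hence (5.1) follows from (2.2) and (2.3) as before. The same equations give $\|W_t\|\le C(\mathcal D^{1/2}+1/t)$. The proof of Proposition 6 applies unchanged once Lemmas 4 and 5 are checked.

*Lemma 4.* If $LW=\lambda W$ with $\lambda\ne0$, then $\tilde W=W-\lambda^{-1}\ell(W)S'$ satisfies $\lambda\tilde W=L_0\tilde W$. The right side is in $L^2$, because the zeroth-order coefficients of $L_0$ decay exponentially. So $\tilde W\in H^1\times H^2\times H^2$. For $\operatorname{Re}\lambda\ge0$ it vanishes by hypothesis, and then $W=0$ as before.

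*Lemma 5.* Assume $\sigma>0$. Let $LW=0$ and $\beta=\ell(W)$. Write this equation in conservation form and integrate once. The linearized viscous fluxes vanish at infinity, and both end states are noncharacteristic. So $W$ has limits $W_l,W_r$, which satisfy the linearized Rankine–Hugoniot relations with speed variation $\beta$.

If $W_r=0$ and $\beta=0$, then $W$ solves the variational equation of the planar profile system and decays at the saddle. It is therefore a multiple of $S'$, and $\ell(W)=0$ gives $W=0$. Thus $W\mapsto(W_r,\beta)$ is injective.

On the kernel, $F_R\to AQ_r(W_r)-Q_l(W_l)$. Here, for real vectors and with coefficients taken at the respective end state,
$$Q(W)=\frac\sigma2\Bigl(\psi^2+\frac pv\phi^2+\frac{c_v}\vartheta\zeta^2\Bigr)-\psi\dot p,\qquad \dot p:=\frac{\zeta-p\phi}v.$$
By Cauchy–Schwarz, $\dot p^2\le(\gamma p/v)(p\phi^2/v+c_v\zeta^2/\vartheta)$. Since $\sigma^2>\gamma p_r/v_r$, the form $Q_r$ is positive definite.

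Finally let $W_r=0$ and $\beta=1$. Then $W_l=(\phi,\psi,\zeta)$ is the derivative of $U_l$ with respect to $\sigma$ along the Hugoniot curve of $U_r$. With $d=v_r-v_l>0$, this curve is given by
$$u_l-u_r=\sigma d,\qquad p_l-p_r=\sigma^2d,\qquad c_v(\vartheta_l-\vartheta_r)=\tfrac12(p_l+p_r)d.$$
These relations imply $(\gamma+1)v_l=(\gamma-1)v_r+2\gamma p_r/\sigma^2$, so $\phi<0$. Differentiating them gives
$$\psi=d-\sigma\phi>0,\qquad \dot p=\sigma(d+\psi)>0,\qquad c_v\zeta+p_l\phi=\sigma d^2.$$
Substituting, and using $\zeta/\vartheta_l=\dot p/p_l+\phi/v_l$, we find
$$-2Q_l(W_l)=d\,\dot p+\sigma d\,\psi-\sigma^2d^2\frac\zeta{\vartheta_l}=d\Bigl(\sigma\psi+\frac{p_r}{p_l}\dot p-\frac{p_l-p_r}{v_l}\phi\Bigr)>0 .$$

Lemma 5 follows as before. This gives (4.3), and Section 6 proves Theorem 2. ∎
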